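\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\id}{\operatorname{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\QCA}{QCA}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
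\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Lattice anomalies and symmetries of UHF-algebras]{Lattice anomalies and locality preserving\\ symmetries of UHF-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the actions of a finite group $G$ by quantum cellular automata on spin systems over $\Z^d$, for every $d$, up to on-site ancillas and conjugation by circuits of finite depth. The equivalence classes form a group isomorphic to $[BG,B\cQ^+]$, where $\cQ$ is the stable group of quantum cellular automata. In particular, a symmetry can be made on-site if and only if its homotopy-theoretic anomaly vanishes, and every anomaly occurs. This extends the known classification on spin chains to all dimensions, and in fact to all discrete proper metric spaces of finite asymptotic dimension. On the plane the resulting group is an extension of $H^2(G,\Q_{>0})$ by $H^4(G,U(1))$.
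\end{abstract}

\maketitle

\section{Introduction}

An action of a finite group $G$ on a matrix algebra is implemented by a projective representation. It comes from a linear representation precisely when a class in $H^2(G,U(1))$ vanishes. A quantum spin system replaces the single matrix algebra by a tensor product of them, indexed by the points of a lattice $X$. The automorphisms of this UHF-algebra that move observables only a bounded distance are called quantum cellular automata (QCA), and we call an action of $G$ by QCA a \emph{symmetry}. The counterparts of linear representations are the infinite tensor product actions, also known as \emph{on-site} symmetries. These are the symmetries to which the usual lattice gauging procedure applies. It is therefore a basic problem to decide when a symmetry becomes on-site after tensoring with on-site symmetries and conjugating by a circuit of finite depth. More generally, one would like to determine the set $\Sym_G(X)$ of symmetries modulo these two operations.

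For $X=\Z$ there is an obstruction in $H^3(G,U(1))$ \cite{EN,KS}. Seifnashri and Shirley \cite{SS} and Bols, De Roeck, De Wilde and Carvalho \cite{BDDC} showed that it is the only one, and $\Sym_G(\Z)\cong H^3(G,U(1))$ by \cite{BDDC}. On the plane there is an analogous class in $H^4(G,U(1))$, see \cite{KX}. However, Shirley, Zhang, Ji and Levin \cite{SZJL} and Tu, Long and Else \cite{TLE} discovered a further obstruction in $H^2(G,\Q_{>0})$. This led to the expectation that lattice anomalies in any dimension are classified by maps from $BG$ to a classifying space of QCA \cite{TLE,CGT}. Ji and Yang \cite{JY1,JY2} constructed such a space by the methods of algebraic $K$-theory and derived obstruction classes from it. Its identity component is the plus construction $B\cQ^+$ of the stable group $\cQ=\cQ(X)$ of QCA. A symmetry $\alpha$ gives a homomorphism $G\to\cQ$ and hence a class
\[
    \an(\alpha)\in[BG,B\cQ^+]\ ,
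\]
its \emph{anomaly}. To our knowledge it has remained open for $d\geq 2$ whether this class is a complete invariant. The difficulty is that a homotopy in a plus construction does not in general come from a conjugation in the group.

Our approach is taken from the equivariant Dixmier-Douady theory of Bianchi and Pennig \cite{BP}, which builds on \cite{DP,EP} (see \cite{Kam} for Kirchberg algebras). For $G$ cyclic and $D=\End(V)^{\otimes\infty}$ they describe the equivariant homotopy type of $\Aut(D\otimes\mathbb{K})$ by the units of equivariant $K$-theory with $V$ inverted. Locality plays no role there, but two of their ideas carry over. The first is to slide an automorphism onto a spare tensor factor by means of the flip, which is what ties composition to the tensor product. On a lattice the flip can be performed over any subset of $X$, and this will give us fibre sequences of plus constructions. The second is that stabilising by the $G$-algebra $D$ replaces the representation ring $R(G)$ by $R(G)[V^{-1}]$. For the regular representation this ring is $\Z[1/|G|]$, so all information about characters is lost. This suggests that after stabilisation an action should be determined by a map out of $BG$, and our main result confirms it.

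\begin{theorem}[Thm.~\ref{thm:main}]
Let $G$ be a finite group and let $X$ be a metric space with finite balls and asymptotic dimension at most $d$, for example $X=\Z^d$. Then $\Sym_G(X)$ is an abelian group under the tensor product, and the anomaly is an isomorphism
\[
    \an\colon\Sym_G(X)\longrightarrow[BG,B\cQ(X)^+]\ .
\]
Two symmetries are equivalent as soon as their anomalies agree on the $(d+2)$-skeleton of $BG$.
\end{theorem}

All ancillas are finite-dimensional. The theorem holds whether or not the local dimensions of a spin system are required to be bounded, and no translation invariance is imposed. For the next statement we allow unbounded local dimensions and write $\QCA_k$ for the group of QCA on $\Z^k$ modulo ancillas and circuits.

\begin{corollary}[Cor.~\ref{cor:lattices}]
The group $\Sym_G(\Z^d)$ has a finite filtration whose successive quotients are subquotients of
\[
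    H^1(G,\QCA_d),\ H^2(G,\QCA_{d-1}),\ \dots,\ H^d(G,\QCA_1),\ H^{d+2}(G,U(1))\ .
\]
For $d=2$ there is a short exact sequence
\[
    0\to H^4(G,U(1))\to\Sym_G(\Z^2)\to H^2(G,\Q_{>0})\to 0\ .
\]
\end{corollary}

The theorem does not require any knowledge of the groups $\QCA_k$, and we do not compute them for $k\geq 3$. We work with the model $B\cQ^+$ throughout and do not compare its obstruction classes with the cocycle formulas in \cite{KX,SZJL,TLE,CGT}.

Section~\ref{sec:prel} contains a criterion for the plus construction to preserve a fibre sequence, followed by the definitions concerning spin systems. In Section~\ref{sec:anomaly} we show that the anomaly is additive and vanishes on on-site symmetries.

The core of the argument is Section~\ref{sec:controlled}. There we adjoin a regular representation at every site and study automorphisms controlled by these ancillas. Sequences of such automorphisms form a group $\Lambda$ that is built from central and from induced pieces (Proposition~\ref{prop:height}). For groups of this kind the plus construction does not change the set of components of the homotopy fixed points (Theorem~\ref{thm:descent}).

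The classification is deduced in Section~\ref{sec:main}. The homotopy groups needed for the corollary are computed in the appendix.

\section{Preliminaries}\label{sec:prel}

\subsection{Preliminaries from homotopy theory}

All groups are discrete, all spaces have the homotopy type of CW-complexes, and $[K,L]$ denotes free homotopy classes. We replace maps by fibrations whenever we take pullbacks or sections. For a finite group $G$ we use the bar construction $EG\to BG$ and denote the $m$-skeleta by $E_m\to B_m$. These are finite complexes.

Let $Y$ be connected and let $P$ be a perfect normal subgroup of $\pi_1(Y)$. The plus construction is an acyclic map $Y\to Y_P^+$ whose kernel on $\pi_1$ is $P$. A map out of $Y$ that kills $P$ extends over $Y_P^+$, uniquely up to contractible choice. In particular, any two acyclic maps with kernel $P$ are equivalent. The construction is compatible with finite products and with coverings whose fundamental group contains $P$, and we use a model that is functorial in $(Y,P)$, see \cite{Ber82,BK}. We write $P(\Gamma)$ for the largest perfect subgroup of a group $\Gamma$, and $Y^+$ for $Y_P^+$ when $P=P(\pi_1(Y))$.

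\begin{theorem}[{\cite[Thm.~6.4]{Ber82}}]\label{thm:berrick}
Let $F\to E\to B$ be a fibre sequence of connected spaces. If $F^+$ is nilpotent and $\pi_1(B)$ acts trivially on $H_*(F;\Z)$, then $F^+\to E^+\to B^+$ is a fibre sequence.
\end{theorem}

The next definition expresses the availability of a spare tensor factor in terms of groups. Conditions of this type go back to Wagoner \cite{Wag}.

\begin{definition}
A normal subgroup $N$ of $\Gamma$ is \emph{displaceable} in $\Gamma$ if for every $\gamma\in\Gamma$ and every finite set $E\subset N$ there is $s\in N$ such that $\gamma$ commutes with all elements of $sEs^{-1}$.
\end{definition}

Central subgroups are displaceable. The image of a displaceable subgroup in a quotient of $\Gamma$ is displaceable in that quotient.

\begin{lemma}\label{lem:displace}
Let $N$ be displaceable in $\Gamma$. Then $P(N)=[N,N]$, the space $BN^+$ is nilpotent, and
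\[
    BN^+\to B\Gamma^+\to B(\Gamma/N)^+
\]
is a fibre sequence.
\end{lemma}

\begin{proof}
Given $\gamma$ and $E$, choose $s$ as in the definition. Since $s^{-1}\gamma s$ commutes with $E$, the element $u=\gamma s^{-1}\gamma^{-1}s\in N$ satisfies
\[
    uau^{-1}=\gamma a\gamma^{-1}\qquad\text{for all }a\in E\ .
\]
Every homology class of $N$ comes from a finitely generated subgroup, so $\Gamma$ acts trivially on $H_*(N)$.

If $\gamma\in N$, then $u$ lies in $N'=[N,N]$. Hence $N$ acts trivially on $H_*(N')$. It also follows that either entry of a commutator in $N$ can be replaced by an element of $N'$ without changing the commutator. Doing this twice shows that $N'$ is perfect, so $P(N)=N'$. The fundamental group of $BN^+$ is therefore abelian, and it acts trivially on the homology of the universal cover $(BN')^+$. Such a space is nilpotent \cite[Sec.~II.2]{HMR}. Now Theorem~\ref{thm:berrick} applies.
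\end{proof}

\subsection{Preliminaries from operator algebras}

Let $X$ be a metric space with finite balls. The closed $R$-neighbourhood of $Y\subset X$ is denoted by $Y^R$. We assume that $X$ has \emph{asymptotic dimension} at most $d$. This means that for every $n\in\N$ there is a partition of $X$ into non-empty \emph{cells} of uniformly bounded diameter, coloured by $0,\dots,d$, such that distinct cells of the same colour have distance greater than $n$. We fix such a partition for every $n$, refer to it as the partition at scale $n$, and write $U_{j,n}$ for the union of its cells of colour $j$.

A \emph{spin system} is an algebraic tensor product $A=\bigotimes_{x\in X}A_x$ of full complex matrix algebras. We put $A_Y=\bigotimes_{x\in Y}A_x$ and note that $A_Y$ is the relative commutant of $A_{X\setminus Y}$. In the \emph{bounded setting} we require $\sup_x\dim A_x<\infty$ for each spin system, in the \emph{unbounded setting} we do not. Unless stated otherwise, either setting may be used.

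A $*$-automorphism $\theta$ of $A$ has \emph{spread} at most $R$ if $\theta(A_x)\subset A_{\{x\}^R}$ for all $x$. Taking commutants shows that $\theta^{-1}$ then has spread at most $R$ as well. A \emph{QCA} is a $*$-automorphism of finite spread. It is \emph{supported} in $Y$ if it is the identity on $A_{X\setminus Y}$, in which case it preserves $A_Y$. QCA with disjoint supports commute. Conjugation by a QCA of spread at most $R$ turns support in $Y$ into support in $Y^R$.

A \emph{layer} is a QCA of the form $\prod_i\Ad w_i$ for unitaries $w_i\in A_{Y_i}$, where the sets $Y_i$ are disjoint and of uniformly bounded diameter. A \emph{circuit} is a finite product of layers.

\begin{definition}
A \emph{symmetry} is a homomorphism $\alpha$ from $G$ to the group of QCA of a spin system. It is \emph{on-site} if $\alpha_g=\bigotimes_x\Ad\rho_x(g)$ for unitary representations $\rho_x$ of $G$. Symmetries $\alpha$ and $\beta$ are \emph{equivalent} if there are on-site symmetries $\rho$ and $\rho'$ such that $\alpha\otimes\rho$ and $\beta\otimes\rho'$ act on the same spin system, up to a sitewise isomorphism, and are conjugate by a circuit. The set of equivalence classes is $\Sym_G(X)$.
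\end{definition}

The following observation is due to Arrighi, Nesme and Werner \cite{ANW}.

\begin{lemma}\label{lem:circuit}
If $\theta$ is a QCA of $A$, then $\theta\otimes\theta^{-1}$ is a circuit of $A\otimes A$. Consequently, symmetries that are conjugate by a QCA are equivalent.
\end{lemma}

\begin{proof}
Let $\theta$ have spread at most $R$ and choose $n>2R$. Let $s_j$ be the flip of the two tensor factors over $U_{j,n}$, so that $s=s_0\cdots s_d$ is the flip over $X$. Both $s$ and the conjugates of the $s_j$ by $\theta\otimes\id$ are layers, and
\[
    \theta\otimes\theta^{-1}=(\theta\otimes\id)\,s\,(\theta\otimes\id)^{-1}\,s\ .
\]
If $\theta$ conjugates $\alpha$ to $\beta$, then this circuit conjugates $\alpha\otimes\id$ to $\beta\otimes\id$.
\end{proof}

To stabilise, we place all spin systems inside one algebra. Let $I$ be a countable set with a function $\dim\colon I\to\N$ that takes every value infinitely often. The elements of $X\times I$ are called \emph{registers}. Put
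\[
    \cA=\bigotimes_{(x,i)\in X\times I}M_{\dim i}(\C)\ .
\]
In the unbounded setting a set $\Sigma$ of registers is \emph{admissible} if it is finite over every site. In the bounded setting we require $\Sigma\subset X\times F$ for a finite set $F\subset I$. The registers in an admissible set form a spin system $\cA(\Sigma)$.

\begin{definition}
The \emph{stable group of QCA} is the subgroup $\cQ=\cQ(X)$ of $\Aut(\cA)$ consisting of the QCA of all $\cA(\Sigma)$, extended by the identity on the remaining registers. We say that such an element \emph{uses} $\Sigma$.
\end{definition}

Every admissible $\Sigma$ has a disjoint admissible copy $\Sigma'$, with a bijection $\Sigma\to\Sigma'$ preserving sites and dimensions. For $Y\subset X$ let $s_Y\in\cQ$ be the \emph{partial flip} that exchanges $\Sigma$ and $\Sigma'$ over the sites in $Y$.

\begin{lemma}\label{lem:flip}
The partial flip $s_Y$ has spread $0$ and support in $Y$, and $s_{Y\sqcup Y'}=s_Ys_{Y'}$. If $\gamma,\theta\in\cQ$ use $\Sigma$ and $\theta$ is supported in $Y$, then $s_Y\theta s_Y^{-1}$ commutes with $\gamma$.
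\end{lemma}

\begin{proof}
The first sentence is clear. For the second, $s_Y\theta s_Y^{-1}$ uses $\Sigma'$.
\end{proof}

\section{The space of anomalies}\label{sec:anomaly}

\subsection{The tensor product on $B\cQ^+$}

Taking $Y=X$ in Lemma~\ref{lem:flip} shows that $\cQ$ is displaceable in itself. Thus $B\cQ^+$ is nilpotent with fundamental group $\cQ^{\mathrm{ab}}$. The commutator subgroup of $\cQ$ consists of the circuits. Indeed, a layer is a commutator because every element of $PU(m)$ is one, and
\[
    [\theta,\eta]\otimes\id\otimes\id=[\theta\otimes\theta^{-1}\otimes\id,\ \eta\otimes\id\otimes\eta^{-1}]
\]
is a circuit by Lemma~\ref{lem:circuit}. In particular, $\QCA_k=\cQ(\Z^k)^{\mathrm{ab}}$.

Let $\cQ^{(2)}$ be the stable group formed with $I\sqcup I$ in place of $I$. A dimension preserving bijection $I\sqcup I\to I$ identifies it with $\cQ$, and we fix one. The tensor product $\cQ\times\cQ\to\cQ^{(2)}$ then induces a multiplication on $B\cQ^+$.

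\begin{lemma}\label{lem:Hspace}
This multiplication makes $B\cQ^+$ a homotopy associative and homotopy commutative $H$-space. In particular, $[K,B\cQ^+]$ is an abelian group for every $K$.
\end{lemma}

\begin{proof}
We follow Loday's argument for $BGL(R)^+$ \cite[Sec.~1.2]{Lod}. The unit, associativity and commutativity laws hold up to the endomorphisms of $\cQ$ induced by dimension preserving injections $j\colon I\to I$. It is therefore enough to show that these induce maps homotopic to the identity.

On a finitely generated subgroup of $\cQ$ the effect of $j$ is conjugation by a sitewise permutation of registers. So $j$ induces the identity on homology, and hence a homotopy equivalence of the nilpotent space $B\cQ^+$. We obtain a homomorphism $j\mapsto[j]$ from the monoid of these injections to the group of pointed homotopy classes of self-equivalences.

If $v$ has infinitely many fixed points of each dimension, then $vi=i$ for some injection $i$, whence $[v]=1$. For arbitrary $j$ choose $i$ such that the complement of $i(I)\cup ji(I)$ is infinite in each dimension. There is then a $v$ as above with $vji=i$, and so $[j]=1$. Homotopy inverses exist because $B\cQ^+$ is connected.
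\end{proof}

\begin{remark}
As for the automorphism groups in \cite{BP,DP}, the tensor product underlies an infinite loop space structure, see \cite{JY1}. Thus $[BG,B\cQ^+]$ is a generalised cohomology group of $BG$. We will only need Lemma~\ref{lem:Hspace}.
\end{remark}

\subsection{The anomaly of a symmetry}

Let $\alpha$ be a symmetry of $A$. Choose a sitewise unital embedding of $A$ into some $\cA(\Sigma)$ and extend $\alpha$ by the identity on the relative commutant. This gives a homomorphism $G\to\cQ$. Any two choices lead to conjugate homomorphisms, because unital embeddings of one matrix algebra into another are unitarily equivalent. As $G$ is finite, every homomorphism $G\to\cQ$ arises from a symmetry.

\begin{definition}
The \emph{anomaly} $\an(\alpha)\in[BG,B\cQ^+]$ is the class of the composition $BG\to B\cQ\to B\cQ^+$.
\end{definition}

Let $V=\ell^2(G)$ be the left regular representation and let $\lambda$ be the associated on-site symmetry of
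\[
    D=\bigotimes_{x\in X}\End(V)\ .
\]

\begin{lemma}\label{lem:additive}
We have $\an(\alpha\otimes\beta)=\an(\alpha)+\an(\beta)$, and $\an(\rho)=0$ if $\rho$ is on-site. Equivalent symmetries have the same anomaly.
\end{lemma}

\begin{proof}
Additivity holds by the definition of the multiplication. For every representation $W$ we have $W\otimes V\cong\C^{\dim W}\otimes V$. Applied at each site, this shows that $\rho\otimes\lambda$ is conjugate to $\id\otimes\lambda$. Hence $\an(\rho)+\an(\lambda)=\an(\lambda)$ in the group $[BG,B\cQ^+]$. The last claim follows since conjugate homomorphisms induce freely homotopic maps.
\end{proof}

\section{Controlled automorphisms of $\cA\otimes D$}\label{sec:controlled}

\subsection{The $G$-group $\Lambda$}

Let $\Delta\subset D$ be the diagonal subalgebra with respect to the basis $G$ of $V$. It is the algebra of locally constant functions on the space $\Omega=G^X$ of \emph{configurations}. Unitaries controlled by such $G$-valued spins are the tool used to disentangle symmetries of chains in \cite{SS,BDDC}. We consider the group of all controlled automorphisms.

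\begin{definition}
Let $\cC\subset\Aut(\cA\otimes D)$ be the group of those QCA of $\cA(\Sigma)\otimes D$, for any admissible $\Sigma$, that fix $\Delta$ pointwise. Again we say that such an element uses $\Sigma$.
\end{definition}

The relative commutant of $\Delta$ in $\cA\otimes D$ is $\cA\otimes\Delta$. An element $\theta\in\cC$ restricts to a $\Delta$-linear automorphism of this algebra. It can therefore be evaluated at $c\in\Omega$, which gives a homomorphism
\[
    \cC\to\cQ\quad,\quad\theta\mapsto\theta[c]\ .
\]
If $\theta$ has spread at most $S$, then so has $\theta[c]$, and the restriction of $\theta[c]$ to $\cA_x$ depends only on the values of $c$ on $\{x\}^S$. Let $\ell(\theta)$ be the supremum of the spreads of all $\theta[c]$. This number may be much smaller than the spread of $\theta$, since it ignores how far away the controlling spins are. The group $G$ acts on $\cC$ by conjugation with $\lambda$. We have
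\begin{equation}\label{eqn:action}
    (\lambda_g\theta\lambda_g^{-1})[c]=\theta[g^{-1}c]\ .
\end{equation}
The function $\ell$ is subadditive and invariant under inversion and under $G$.

\begin{lemma}\label{lem:commute}
Elements of $\cC$ that use disjoint sets of registers commute. In particular, if $\theta[c]=\id$ for all $c\in\Omega$, then $\theta$ is central in $\cC$.
\end{lemma}

\begin{proof}
Let $\theta$ and $\eta$ use disjoint sets $\Sigma$ and $\Sigma'$. For $a\in\cA(\Sigma)$ both $a$ and $\theta(a)\in\cA(\Sigma)\otimes\Delta$ are fixed by $\eta$, so $\theta\eta(a)=\eta\theta(a)$. By symmetry $\theta\eta$ and $\eta\theta$ agree on $\cA\otimes\Delta$.

The algebra $D$ is generated by $\Delta$ and by unitaries $t$ that permute the basis of $V$ at one site. Since $t$ normalises $\Delta$, we have $\theta(t)=ut$ and $\eta(t)=u't$ with $u\in\cA(\Sigma)\otimes\Delta$ and $u'\in\cA(\Sigma')\otimes\Delta$. Hence $\theta\eta(t)=u'ut=uu't=\eta\theta(t)$. Finally, if all $\theta[c]$ are trivial, then $\theta$ fixes $\cA$ and so uses the empty set.
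\end{proof}

We will treat all scales at once by passing to sequences, a device familiar from controlled $K$-theory \cite{Bar,GTY}. For $k\in\N$ put
\[
    \Lambda_k=\Big\{(\theta_n)_{n\geq k}\ \Big|\ \theta_n\in\cC,\ \sup_n\ell(\theta_n)<\infty\Big\}
    \qquad\text{and}\qquad
    \Lambda=\colim_k\Lambda_k\ ,
\]
where the connecting maps forget the first entry. Thus two sequences define the same element of $\Lambda$ if they agree for large $n$. These are $G$-groups, that is, groups with an action of $G$ by automorphisms. Constant sequences give compatible equivariant homomorphisms
\[
    \cQ\to\Lambda_k\quad,\quad\gamma\mapsto(\gamma\otimes\id_D)_{n\geq k}\ ,
\]
where $G$ acts trivially on $\cQ$. Applying flips over all of $X$ in each entry and using Lemma~\ref{lem:commute}, we see that $\Lambda_k$ and $\Lambda$ are displaceable in themselves. By Lemma~\ref{lem:displace},
\begin{equation}\label{eqn:perfect}
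    P(\Lambda_k)=[\Lambda_k,\Lambda_k]\qquad\text{and}\qquad P(\Lambda)=[\Lambda,\Lambda]\ .
\end{equation}

\subsection{A filtration of $\Lambda$ by supports}

\begin{definition}\label{def:height}
Let $\Gamma$ be a $G$-group. A subgroup $N$ is \emph{induced} if it is the internal direct product of normal subgroups $N_g$ of $\Gamma$, indexed by $g\in G$, such that $g\cdot N_{g'}=N_{gg'}$. We say that $\Gamma$ has \emph{height} at most $h$ if there is a finite series
\[
    1=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_r=\Gamma
\]
of $G$-invariant normal subgroups with the following property. Each $\Gamma_i/\Gamma_{i-1}$ is either central in $\Gamma/\Gamma_{i-1}$, or induced and displaceable in $\Gamma/\Gamma_{i-1}$, and at most $h$ of these steps are not central.
\end{definition}

\begin{prop}\label{prop:height}
The $G$-group $\Lambda$ has height at most $d+1$.
\end{prop}

\begin{proof}
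Let $\Phi\subset\Lambda$ consist of the sequences with $\theta_n[c]=\id$ for all $c$ and all large $n$. It is $G$-invariant, and central by Lemma~\ref{lem:commute}. So it suffices to consider $\bar\Lambda=\Lambda/\Phi$. An element of this group is determined by the functions $c\mapsto\theta_n[c]$ for large $n$.

Given sets $Y_n(c)\subset X$, say that $\theta\in\bar\Lambda$ is \emph{supported near} $Y_n(c)$ if there is an $R$ such that $\theta_n[c]$ is supported in $Y_n(c)^R$ for all $c$ and all large $n$. These elements form a normal subgroup, because $\ell$ is bounded along every sequence. Choose a point $x_v$ in every cell $v$, and let $U_{j,n}^g(c)$ be the union of the cells $v$ at scale $n$ that have colour $j$ and satisfy $c(x_v)=g$. Define
\begin{align*}
    L_j&=\{\theta\ |\ \theta\text{ is supported near }U_{0,n}\cup\dots\cup U_{j,n}\}\ ,\\
    K_j&=\{\theta\ |\ \theta\text{ is supported near }U_{j,n}\}\ ,\\
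    K_{j,g}&=\{\theta\ |\ \theta\text{ is supported near }U_{j,n}^g(c)\}\ .
\end{align*}
Then $L_{-1}=1$ and $L_d=\bar\Lambda$. By \eqref{eqn:action} the groups $L_j$ and $K_j$ are $G$-invariant and $g\cdot K_{j,g'}=K_{j,gg'}$. We claim that for $0\leq j\leq d$ the first step in
\[
    L_{j-1}\subset L_{j-1}K_j\subset L_j
\]
is induced and displaceable, while the second is central. This will prove the proposition.

\smallskip\noindent\emph{The second step is central.} Let $\theta\in L_j$ and $\gamma\in\bar\Lambda$. Choose $R$ such that $\theta_n[c]$ is supported in $Y_n=(U_{0,n}\cup\dots\cup U_{j,n})^R$ for large $n$. Choose $\Sigma_n$ such that both $\theta_n$ and $\gamma_n$ use $\Sigma_n$, and let $s=(s_{Y_n})$ be the corresponding sequence of partial flips. By Lemma~\ref{lem:flip} the element $s\theta s^{-1}$ commutes with $\gamma$. Splitting $Y_n$ into $U_{j,n}^R$ and its complement shows that $s\in L_{j-1}K_j$. Hence $\theta$ commutes with $\gamma$ modulo $L_{j-1}K_j$.

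\smallskip\noindent\emph{The first step is displaceable.} Apply the same construction to a finite subset of $K_j$, with $Y_n=U_{j,n}^R$. This time $s\in K_j$. So $K_j$ is displaceable in $\bar\Lambda$, and its image is displaceable in $\bar\Lambda/L_{j-1}$.

\smallskip\noindent\emph{The first step is induced.} For fixed $R$ and $n>2R$ the sets $U_{j,n}^g(c)^R$, $g\in G$, are pairwise disjoint. The subgroups $K_{j,g}$ of $K_j$ therefore commute, and their product is direct.

To see that they generate $K_j$, let $\theta\in K_j$. Choose $R$ such that, for large $n$, we have $\ell(\theta_n)\leq R$ and every $\theta_n[c]$ is supported in $U_{j,n}^R$. Fix such an $n>3R$. Suppose that $\theta_n$ uses $\Sigma$ and has spread at most $S$. If $v$ is a cell of colour $j$, then $v^{2R}\cap U_{j,n}^R=v^R$. Hence $\theta_n[c]$ restricts to an automorphism of the matrix algebra $\cA(\Sigma)_{v^R}$, and this restriction depends only on the values of $c$ on the finite set $v^{R+S}$. Choosing an implementing unitary for each of these finitely many possibilities gives a unitary
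\[
    w_v\in\cA(\Sigma)_{v^R}\otimes(\Delta\cap D_{v^{R+S}})\ .
\]
Let $p_{v,g}\in\Delta$ be the indicator function of $\{c\ |\ c(x_v)=g\}$ and define
\[
    \theta_n^g=\prod_{v\text{ of colour }j}\Ad\big(w_vp_{v,g}+1-p_{v,g}\big)\ .
\]
The unitaries in this product commute with each other and with $\Delta$. Their supports are uniformly bounded, and only finitely many of them contain a given site. Thus $\theta_n^g\in\cC$. The automorphism $\theta_n^g[c]$ agrees with $\theta_n[c]$ over $U_{j,n}^g(c)^R$ and is the identity elsewhere. In particular, $\ell(\theta_n^g)\leq R$. We obtain elements $\theta^g\in K_{j,g}$ with $\theta=\prod_g\theta^g$ in $\bar\Lambda$.

The support of $\theta_n^g[c]$ is contained in that of $\theta_n[c]$. So if $\theta\in L_{j-1}$, then all $\theta^g$ lie in $L_{j-1}$. It follows that
\[
    L_{j-1}K_j/L_{j-1}\ \cong\ \prod_{g\in G}K_{j,g}/(K_{j,g}\cap L_{j-1})\ ,
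\]
which is the required decomposition.
\end{proof}

\subsection{Homotopy fixed points of $B\Lambda^+$}

To a $G$-group $\Gamma$ we associate two spaces over $BG$,
\[
    \cB(\Gamma)=B(\Gamma\rtimes G)\qquad\text{and}\qquad\cB^+(\Gamma)=B(\Gamma\rtimes G)^+_{P(\Gamma)}\ .
\]
Their fibres are $B\Gamma$ and $B\Gamma^+$. For a space $Y$ over $BG$ let $\Sec Y$ be its space of sections and let $\Sec_mY$ be the space of sections over $B_m$. Homotopies between sections are always through sections. Thus $\Sec\cB^+(\Gamma)$ is the space of homotopy fixed points of $B\Gamma^+$. The set $\pi_0\Sec\cB(\Gamma)$ consists of the \emph{splittings} $G\to\Gamma\rtimes G$ of the projection, up to conjugation by $\Gamma$. We use the same letter for a splitting and for the sections it induces.

Let $N\subset\Gamma$ be a $G$-invariant normal subgroup, put $\bar\Gamma=\Gamma/N$, and let $\sigma$ be a splitting for $\bar\Gamma$. Pulling back $\cB(\Gamma)\to\cB(\bar\Gamma)$ and $\cB^+(\Gamma)\to\cB^+(\bar\Gamma)$ along $\sigma$ gives a map $F_\sigma\to F'_\sigma$ of spaces over $BG$.

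\begin{lemma}\label{lem:fibres}
In this situation the following statements hold.
\begin{enumerate}[(i)]
\item If $N$ is central, then $F_\sigma\to F'_\sigma$ is an equivalence, and the fibres of both spaces are $K(N,1)$.
\item If $N=\prod_gN_g$ is induced and displaceable, then $F_\sigma\to F'_\sigma$ is equivalent over $BG$ to
\[
    EG\times_G\Map(G,BN_1)\longrightarrow EG\times_G\Map(G,BN_1^+)\ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $F_\sigma\simeq B\Pi$, where $\Pi\subset\Gamma\rtimes G$ is the preimage of $\sigma(G)$. It is an extension of $G$ by $N$. In both cases Lemma~\ref{lem:displace} shows that $F_\sigma\to F'_\sigma$ restricts to $BN\to BN^+$ on the fibres. The map is therefore acyclic with kernel $P(N)$, so it is the plus construction of $B\Pi$ with respect to $P(N)$. This proves (i), where $P(N)=1$.

For (ii) write $\bar a\in G$ for the image of $a\in\Pi$. Choose a set-theoretic section $\tau\colon G\to\Pi$ and let $p\colon N\to N_1$ be the projection. The functions
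\[
    f_a\colon G\to N_1\quad,\quad f_a(g)=p\big(\tau(g)^{-1}\,a\,\tau(\bar a^{-1}g)\big)
\]
satisfy $f_{ab}(g)=f_a(g)f_b(\bar a^{-1}g)$. So $a\mapsto(f_a,\bar a)$ is a homomorphism from $\Pi$ to the wreath product $\Map(G,N_1)\rtimes G$ (the Kaloujnine-Krasner construction). It covers the identity of $G$ and maps $N_g$ isomorphically onto the $g$-th factor. Hence it is an isomorphism, and $B\Pi\simeq EG\times_G\Map(G,BN_1)$. The map displayed in (ii) is acyclic with kernel $\Map(G,P(N_1))=P(N)$. The claim now follows from the uniqueness of the plus construction.
\end{proof}

Let $K\subset BG$ be a subcomplex with preimage $\widetilde K\subset EG$. For any space $F$, the space of sections of $EG\times_G\Map(G,F)$ over $K$ is
\begin{equation}\label{eqn:shapiro}
    \Map_G\big(\widetilde K,\Map(G,F)\big)\cong\Map(\widetilde K,F)\ .
\end{equation}
The same holds for subcomplexes of $BG\times[0,1]$.

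\begin{theorem}\label{thm:descent}
Let $\Gamma$ be a $G$-group of height at most $h$.
\begin{enumerate}[(i)]
\item All homotopy fibres of $\Sec\cB(\Gamma)\to\Sec\cB^+(\Gamma)$ are non-empty and connected. In particular, this map is a bijection on $\pi_0$.
\item Let $s$ and $t$ be sections of $\cB^+(\Gamma)$, let $m\geq1$, and let $H$ be a homotopy from $s$ to $t$ over $B_{m+h}$. Then the restriction of $H$ to $B_m$ extends to a homotopy from $s$ to $t$ over $BG$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on the length of the series in Definition~\ref{def:height}. Both statements are clear for the trivial group. Let $N=\Gamma_1$ and assume that they hold for $\bar\Gamma=\Gamma/N$.

(i) Let $T$ be the pullback of $\cB^+(\Gamma)\to\cB^+(\bar\Gamma)$ to $\cB(\bar\Gamma)$. The map in question factors as
\[
    \Sec\cB(\Gamma)\longrightarrow\Sec T\longrightarrow\Sec\cB^+(\Gamma)\ .
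\]
The second arrow is a pullback of $\Sec\cB(\bar\Gamma)\to\Sec\cB^+(\bar\Gamma)$, so its homotopy fibres are non-empty and connected. The first arrow is a map over $\Sec\cB(\bar\Gamma)$. Every component of this base contains a splitting $\sigma$, and on the fibres over $\sigma$ the map is $\Sec F_\sigma\to\Sec F'_\sigma$. If $N$ is central, this is an equivalence. Otherwise Lemma~\ref{lem:fibres} and \eqref{eqn:shapiro} identify it with $BN_1\to BN_1^+$, because $EG$ is contractible. The homotopy fibre of that map is acyclic, hence non-empty and connected. So both arrows have non-empty connected homotopy fibres, and the same is true for their composition.

(ii) Put $\varepsilon=0$ if $N$ is central and $\varepsilon=1$ otherwise. Then $\bar\Gamma$ has height at most $h-\varepsilon$. Denote images in $\cB^+(\bar\Gamma)$ by a bar. By induction the restriction of $\bar H$ to $B_{m+\varepsilon}$ extends to a homotopy from $\bar s$ to $\bar t$ over $BG$. Pull back the fibration $\cB^+(\Gamma)\to\cB^+(\bar\Gamma)$ along this homotopy. By (i) the section $\bar s$ is homotopic to a splitting $\sigma$. The pullback is therefore fibre homotopy equivalent to $F'_\sigma\times[0,1]$ over $BG\times[0,1]$. Write
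\[
    J_m=BG\times\{0,1\}\ \cup\ B_m\times[0,1]\ .
\]
Together $s$, $t$ and $H$ form a section of the pullback over $J_{m+\varepsilon}$. We have to extend its restriction to $J_m$ over $BG\times[0,1]$.

If $N$ is central, the fibre is $K(N,1)$. All cells outside $J_m$ have dimension at least $m+2\geq3$, so there is no obstruction.

In the other case \eqref{eqn:shapiro} turns our section into a map $\widetilde J_{m+1}\to BN_1^+$. Collapsing the two copies of $EG$ shows that $\widetilde J_m$ is homotopy equivalent to the unreduced suspension of $E_m$, a complex of dimension at most $m+1$. Likewise $\widetilde J_{m+1}$ is equivalent to the suspension of $E_{m+1}$, which is $(m+1)$-connected. Hence the inclusion $\widetilde J_m\subset\widetilde J_{m+1}$ is null-homotopic. The restriction of our map to $\widetilde J_m$ is then null-homotopic as well, and so it extends over $EG\times[0,1]$.
\end{proof}

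\section{Symmetries of spin systems and maps out of $BG$}\label{sec:main}

\subsection{Comparison between $\Sym_G(X)$ and $[BG,B\cQ^+]$}

Theorem~\ref{thm:descent} applies to $\Lambda$ with $h=d+1$. It remains to transfer its conclusions to $\cQ$. Since $G$ acts trivially on $\cQ$, we have $\cB^+(\cQ)\simeq B\cQ^+\times BG$. Sections of this space correspond to maps $BG\to B\cQ^+$, and the splitting $g\mapsto(\alpha_g,g)$ corresponds to $\an(\alpha)$.

Identify $D$ with the registers $X\times\{i\}$, where $i$ is an element of dimension $|G|$ in the second copy of $I$. Then $\cC$ and $\lambda(G)$ lie in $\cQ^{(2)}\cong\cQ$. Evaluating a sequence at its first entry defines a homomorphism
\[
    e_k\colon\Lambda_k\rtimes G\to\cQ\quad,\quad\big((\theta_n)_{n\geq k},g\big)\mapsto\theta_k\lambda_g\ .
\]
Together with the projection to $G$ it induces a map $r_k\colon\cB^+(\Lambda_k)\to B\cQ^+\times BG$ over $BG$.

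\begin{lemma}\label{lem:retract}
The spaces $\cB^+(\Lambda_k)$ have the following properties.
\begin{enumerate}[(i)]
\item The composition of $B\cQ^+\times BG\simeq\cB^+(\cQ)\to\cB^+(\Lambda_k)$ with $r_k$ is homotopic over $BG$ to the identity.
\item For every $m$ and $i\in\{0,1\}$ the natural map
\[
    \colim_k\pi_i\Sec_m\cB^+(\Lambda_k)\to\pi_i\Sec_m\cB^+(\Lambda)
\]
is bijective, where the trivial splitting serves as the basepoint.
\end{enumerate}
\end{lemma}

\begin{proof}
The first component of the composition in (i) is induced by $(\gamma,g)\mapsto\gamma\otimes\lambda_g$. It is therefore the sum of the projection to $B\cQ^+$ and the pullback of $\an(\lambda)$. The latter vanishes by Lemma~\ref{lem:additive}.

The homotopy colimit of the acyclic maps $\cB(\Lambda_k)\to\cB^+(\Lambda_k)$ is an acyclic map out of $\cB(\Lambda)$. By \eqref{eqn:perfect} its kernel on $\pi_1$ is $P(\Lambda)$. So $\cB^+(\Lambda)$ is the homotopy colimit of the $\cB^+(\Lambda_k)$, and (ii) follows because $B_m$ is a finite complex.
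\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a finite group and let $X$ be a metric space with finite balls and asymptotic dimension at most $d$. For symmetries $\alpha$ and $\beta$ the following are equivalent:
\begin{enumerate}[(a)]
\item $\alpha$ and $\beta$ are equivalent,
\item $\an(\alpha)=\an(\beta)$,
\item $\an(\alpha)$ and $\an(\beta)$ have the same restriction to $B_{d+2}$.
\end{enumerate}
Moreover, every class in $[BG,B\cQ^+]$ is the anomaly of a symmetry. Hence $\Sym_G(X)$ is a group under the tensor product and $\an$ is an isomorphism onto $[BG,B\cQ^+]$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:additive} shows that (a) implies (b), and (b) clearly implies (c).

\smallskip\noindent\emph{Step 1: (c) implies (a).} Regard $\alpha$ and $\beta$ as homomorphisms to $\cQ$. They define splittings $g\mapsto(\alpha_g,g)$ and $g\mapsto(\beta_g,g)$ of $\Lambda\rtimes G$. By (c) the corresponding sections of $\cB^+(\Lambda)$ are homotopic over $B_{d+2}$. By Proposition~\ref{prop:height} and Theorem~\ref{thm:descent}~(ii) with $m=1$, they are homotopic over $BG$. Theorem~\ref{thm:descent}~(i) now shows that the two splittings are conjugate by some $(\theta_n)\in\Lambda$. As $G$ is finite, there is an $n$ with
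\[
    \theta_n\circ(\alpha_g\otimes\lambda_g)\circ\theta_n^{-1}=\beta_g\otimes\lambda_g\qquad\text{for all }g\in G\ .
\]
This is an identity between QCA of $\cA(\Sigma)\otimes D$ for some admissible $\Sigma$. By Lemma~\ref{lem:circuit} the symmetries $\alpha$ and $\beta$ are equivalent.

\smallskip\noindent\emph{Step 2: for every $f\in[BG,B\cQ^+]$ there is a symmetry whose anomaly agrees with $f$ on all $B_m$.} View $f$ as a section of $\cB^+(\cQ)$. By Theorem~\ref{thm:descent}~(i) its image in $\cB^+(\Lambda)$ is homotopic to a splitting $\sigma$. Since $G$ is finite, $\sigma$ lifts to compatible splittings $\sigma_k$ of $\Lambda_k\rtimes G$ for all large $k$.

Fix $m$. By Lemma~\ref{lem:retract}~(ii) there is a $k$ such that $\sigma_k$ and the image of $f$ are homotopic sections of $\cB^+(\Lambda_k)$ over $B_m$. Apply $r_k$ to this homotopy. Lemma~\ref{lem:retract}~(i) shows that the symmetry $\alpha^{(m)}=e_k\circ\sigma_k$ satisfies
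\[
    \an(\alpha^{(m)})|_{B_m}=f|_{B_m}\ .
\]
By Step 1 all $\alpha^{(m)}$ with $m\geq d+2$ are equivalent, so they have the same anomaly. Thus $\alpha^{(d+2)}$ has the required property.

\smallskip\noindent\emph{Step 3: a class in $[BG,B\cQ^+]$ that vanishes on all $B_m$ is zero.} Let $T_m$ be the fundamental group of $\Map(B_m,B\cQ^+)\simeq\Sec_m\cB^+(\cQ)$ at the constant map. By the Milnor exact sequence \cite[Sec.~IX.3]{BK} it suffices to verify the Mittag-Leffler condition for the tower $(T_m)$.

Let $m\geq1$, let $y\in T_m$ lie in the image of $T_{m+d+1}$, and let $m'\geq m$. By Theorem~\ref{thm:descent}~(ii) the image of $y$ in $\pi_1\Sec_m\cB^+(\Lambda)$ lifts to $\pi_1\Sec_{m'}\cB^+(\Lambda)$. By Lemma~\ref{lem:retract}~(ii) the same is true with some $\Lambda_k$ in place of $\Lambda$. Applying $r_k$ we find that $y$ lies in the image of $T_{m'}$. So the images of the $T_{m'}$ in $T_m$ are constant for $m'\geq m+d+1$, as required.

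\smallskip
Steps 2 and 3 show that $\an$ is surjective. The last statement follows from its additivity.
\end{proof}

\begin{remark}
Step 1 shows which ancillas are needed. Apart from ancillas on which $G$ acts trivially, one copy of the regular representation at each site is always enough.
\end{remark}

\subsection{Cohomological invariants}

Write $\pi_i=\pi_i(B\cQ^+)$ and let $P_i$ be the $i$-th Postnikov section of $B\cQ^+$. The $H$-space structure passes to $P_i$, and we have exact sequences of abelian groups
\begin{equation}\label{eqn:postnikov}
    H^i(G,\pi_i)\to[BG,P_i]\to[BG,P_{i-1}]\ .
\end{equation}

\begin{corollary}\label{cor:filtration}
For $G$ and $X$ as in Theorem~\ref{thm:main} there is a filtration
\[
    \Sym_G(X)=F^0\supset F^1\supset\dots\supset F^{d+2}=0
\]
such that $F^{i-1}/F^i$ is a subquotient of $H^i(G,\pi_i)$. In particular, the $|G|^{d+2}$-th tensor power of any symmetry is equivalent to an on-site symmetry.
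\end{corollary}

\begin{proof}
Let $F^i$ be the kernel of the map to $[BG,P_i]$. The claim about the quotients follows from \eqref{eqn:postnikov}. A map that is null-homotopic in $P_{d+2}$ is null-homotopic on $B_{d+2}$, so $F^{d+2}=0$ by Theorem~\ref{thm:main}. Each of the $d+2$ quotients is annihilated by $|G|$.
\end{proof}

\begin{corollary}\label{cor:lattices}
In the unbounded setting $\Sym_G(\Z^d)$ has a finite filtration whose successive quotients are subquotients of $H^i(G,\QCA_{d+1-i})$ for $1\leq i\leq d$ and of $H^{d+2}(G,U(1))$. For $d=2$ there is a short exact sequence
\[
    0\to H^4(G,U(1))\to\Sym_G(\Z^2)\to H^2(G,\Q_{>0})\to0\ .
\]
\end{corollary}

\begin{proof}
A finite group has no cohomology in positive degrees with coefficients in a $\Q$-vector space. Proposition~\ref{prop:homotopy} therefore gives
\[
    H^{d+2}(G,\pi_{d+2})\cong H^{d+2}(G,\Q/\Z)\cong H^{d+2}(G,U(1))
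\]
and $[BG,B\cQ^+]\cong[BG,P_{d+2}]$. Together with Corollary~\ref{cor:filtration} it also gives the first statement.

Let $d=2$. By Proposition~\ref{prop:homotopy} and Remark~\ref{rem:low} we have $P_3=K(\Q_{>0},2)$. The group $\Q_{>0}$ is free abelian, so $P_3$ has free homology concentrated in even degrees. Hence $H^5(P_3;\pi_4)=0$, and $P_4\to P_3$ has a section. This makes the second map in \eqref{eqn:postnikov} surjective for $i=4$. The kernel of the first map is the image of $[BG,\Omega P_3]=H^1(G,\Q_{>0})=0$.
\end{proof}

For $d=1$ the same computation gives $\Sym_G(\Z)\cong H^3(G,U(1))$, in agreement with \cite{BDDC}. For $d=1,2$ the subgroup $H^{d+2}(G,U(1))$ restricts to zero on $B_{d+1}$, so the skeleton in Theorem~\ref{thm:main} cannot be lowered in general.

\appendix
\section{The homotopy groups of $B\cQ(\Z^d)^+$}

In this appendix $X=\Z^d$ and we work in the unbounded setting. The delooping behind the next result is due to Ji and Yang \cite{JY1}, see also \cite{JY2}. We include a proof for our model. It is used only in Corollary~\ref{cor:lattices}.

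\begin{prop}\label{prop:homotopy}
We have $\pi_i\cong\QCA_{d+1-i}$ for $1\leq i\leq d$ and $\pi_{d+1}=0$. The group $\pi_{d+2}$ is the direct sum of $\Q/\Z$ and a $\Q$-vector space, and $\pi_i$ is a $\Q$-vector space for $i>d+2$.
\end{prop}

\begin{proof}
For $0\leq k\leq d$ let $Q_k\subset\cQ$ consist of the elements supported within a finite distance of $\Z^k\times\{0\}$. For $k\geq1$ define $Q_k^>$ and $Q_k^<$ in the same way from the halves $x_k\geq0$ and $x_k\leq0$ of this set. Then $Q_d=\cQ$ and $Q_k^>\cap Q_k^<=Q_{k-1}$. By Lemma~\ref{lem:flip} all of these subgroups are displaceable in $\cQ$. Splitting a partial flip into two halves, as in the proof of Proposition~\ref{prop:height}, gives
\begin{equation}\label{eqn:halves}
    [Q_k,Q_k]\subset Q_k^>Q_k^<\ .
\end{equation}

\smallskip\noindent\emph{The groups $Q_k^>$ and $Q_k^<$ are acyclic.} A finitely generated subgroup $E\subset Q_k^>$ uses an admissible set $\Sigma$ lying within a finite distance of the half-space. Choose disjoint copies $\Sigma_j$ of $\Sigma_0=\Sigma$ for $j\in\Z$, where $\Sigma_j$ is translated by $|j|$ in the $k$-th direction. Their union is finite over every site. Let $\psi\colon E\to Q_k^>$ let an element act simultaneously on all $\Sigma_j$ with $j\geq1$, and let $t\in Q_k^>$ move each $\Sigma_j$ to $\Sigma_{j-1}$. Then $a=t\psi(a)t^{-1}\psi(a)^{-1}$ for all $a\in E$. A group in which every finitely generated subgroup admits such a pair $(\psi,t)$ is called binate, and binate groups are acyclic \cite{Ber89}. The argument for $Q_k^<$ is the same.

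\smallskip\noindent\emph{Delooping.} Lemma~\ref{lem:displace} now yields
\[
    BQ_k^+\simeq B(Q_k/Q_k^<)^+\qquad\text{and}\qquad BQ_{k-1}^+\simeq\Omega B(Q_k^>/Q_{k-1})^+\ .
\]
The group $Q_k^>/Q_{k-1}$ is perfect, so by \eqref{eqn:halves} it is the commutator subgroup of $Q_k/Q_k^<$. Thus $B(Q_k^>/Q_{k-1})^+$ is the universal cover of $BQ_k^+$, and
\[
    \pi_{i+1}(BQ_k^+)\cong\pi_i(BQ_{k-1}^+)\qquad\text{for }i\geq1\ .
\]
Moreover, $\cQ(\Z^k)\subset Q_k$ is a homology isomorphism. Indeed, a finitely generated subgroup $E\subset Q_k$ is conjugated into $\cQ(\Z^k)$ by exchanging the registers it uses outside $\Z^k$ with unused registers at the nearest sites of $\Z^k$. This exchange commutes with $E\cap\cQ(\Z^k)$, which gives injectivity as well as surjectivity. Hence $\pi_1(BQ_k^+)\cong\QCA_k$. This proves the claim for $i\leq d$ and shows that $\pi_{d+i}\cong\pi_i(BQ_0^+)$ for $i\geq1$.

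\smallskip\noindent\emph{The group $Q_0$.} It is the colimit of the groups $PU(n)$ along the maps $u\mapsto u\otimes1$, with $n$ ordered by divisibility. In particular, it is perfect, so $\pi_{d+1}=0$. Let $U_\otimes$ be the corresponding colimit of the discrete groups $U(n)$. It is displaceable in itself, so $BU_\otimes^+$ is nilpotent.

For fixed $i$ the corner inclusions $U(n)\to U(n+1)$ of discrete groups induce isomorphisms on $H_i$ once $n$ is large \cite{Sah}. Since $u\otimes1_m$ is an $m$-fold block sum, $U_\otimes$ has the homology of the telescope of the power maps of the $H$-space $BU(\infty)^+$. This telescope is a rationalisation. It follows that all homotopy groups of $BU_\otimes^+$ are $\Q$-vector spaces \cite{HMR}.

Now apply Lemma~\ref{lem:displace} to the central extension $U(1)\to U_\otimes\to Q_0$. It gives $\pi_i(BQ_0^+)\cong\pi_i(BU_\otimes^+)$ for $i\geq3$ and an exact sequence
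\[
    0\to\pi_2(BU_\otimes^+)\to\pi_2(BQ_0^+)\to U(1)\to U_\otimes^{\mathrm{ab}}\cong U(1)\otimes\Q\ .
\]
The kernel of the last map is the group $\Q/\Z$ of roots of unity. The resulting extension splits because $\pi_2(BU_\otimes^+)$ is divisible.
\end{proof}

\begin{remark}\label{rem:low}
The index of Gross, Nesme, Vogts and Werner \cite{GNVW} is an isomorphism $\QCA_1\cong\Q_{>0}$. By the work of Freedman and Hastings \cite{FH}, see also \cite{Haah}, every QCA on $\Z^2$ is stably a product of a circuit and a permutation of registers with bounded displacement.

In the unbounded setting such a permutation lies in $Q_2^>Q_2^<$. To see this, restrict it to a partial bijection of the registers in the upper half-plane. The registers that lose their image or their preimage lie near the horizontal axis. Attach to each of them an outgoing or incoming horizontal ray of unused registers, placed on the side facing away from the vertical axis. Only finitely many rays pass through any site. We obtain an element of $Q_2^>$ that agrees with the given permutation far above the axis. Since $Q_2^>$ and $Q_2^<$ are perfect, $\QCA_2=0$.
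\end{remark}

\end{document}
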